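\documentclass[a4paper, reqno, 10pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1.25in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{corthma}{Corollary to Theorem A}
\numberwithin{equation}{section}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\cInd}{\text{c-Ind}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tp}{\mathrm{top}}

\title[Integrality for unramified groups]{On the integrality of locally algebraic representations of unramified groups}
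\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Schneider and Teitelbaum conjectured that the universal spherical module of an algebraic weight has a non-zero unitary completion at every integral character of its Hecke algebra. We prove this for all unramified groups over unramified $p$-adic fields, in any rank, when $p$ is at least the Coxeter number and the weight lies in the closed lowest alcove. We deduce the Breuil--Schneider conjecture for crystalline representations in this range with no genericity assumption, and cases of the Schneider--Teitelbaum conjecture in arbitrarily large weights.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathbf G$ be a reductive group scheme over $\Zp$, and put $G=\mathbf G(\Qp)$ and $K=\mathbf G(\Zp)$. By restriction of scalars, this includes every unramified group over an unramified extension $F$ of $\Qp$. Let $E/\Qp$ be a large finite extension with ring of integers $\OO$. Let $\sigma$ be the irreducible algebraic representation of $\mathbf G_E$ of highest weight $\mu$, and let $\sigma^\circ\subseteq\sigma$ be the Weyl module over $\OO$. Consider
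\[
\UU=\cInd_K^G\sigma^\circ,\qquad \HH=\mathrm{End}_G(\UU),\qquad \pi_\xi=\UU\otimes_{\HH,\xi}E,
\]
where $\xi:\HH\to E$ is a character. Then $\pi_\xi$ is the tensor product of $\sigma$ with a smooth representation. For $\xi$ outside a hypersurface, the smooth factor is an irreducible unramified principal series.

Suppose that $\pi_\xi$ has a non-zero $G$-invariant seminorm. Its supremum on the image of $\UU$ is positive and is attained on $\sigma^\circ$. Since $\HH$ preserves $\UU$, we get
\begin{equation}\label{cond}
\xi(\HH)\subseteq\OO .
\end{equation}
This is the form that Emerton's necessary conditions \cite[Lemma 4.4.2]{Eme06} take for $\pi_\xi$. Schneider and Teitelbaum \cite{ST06} conjectured for split groups that \eqref{cond} is also sufficient for a non-zero invariant seminorm to exist. The conjecture was extended to $\Qp$-rational weights in \cite{BS07}, where it underlies the crystalline case of the Breuil--Schneider conjecture.

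For $\mathrm{GL}_2$ and small weights, it can be proved on the Bruhat--Tits tree \cite{Bre03,Vig08,dI13}. In higher rank, the closest earlier work is that of Gro\ss e-Kl\"onne \cite{GK14}. He gave a criterion on the building for the freeness of the specializations of $\UU$, and verified it in a range of cases for split groups over $\Qp$. The trivial weight for $\mathrm{GL}_3$ was treated in \cite{BO03}. For $\mathrm{GL}_n(F)$ with $p\nmid 2n$, patching gives the generic crystalline case in the extended Fontaine--Laffaille range \cite{CEG}.

Let $h$ be the largest Coxeter number of a factor of the absolute root system of $\mathbf G$. Following \cite{PT02}, we call $\mu$ \emph{$p$-small} if $\langle\mu+\rho,\alpha^\vee\rangle\le p$ for all positive absolute roots $\alpha$. We say that $\mathbf G$ satisfies (Z) if it has relative fundamental coweights (see the notation below). Adjoint groups satisfy (Z), and so do restrictions of scalars of split groups with connected centre.

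\begin{theorema}[Theorem \ref{thmA}]
Assume that $p\ge h$ and that $\mu$ is $p$-small.
\begin{enumerate}
\item If $\mathbf G$ satisfies {\rm (Z)}, then $\UU$ is a free $\HH$-module. Hence $\UU\otimes_{\HH,\xi}\OO$ is an integral structure in $\pi_\xi$ whenever \eqref{cond} holds.
\item For any $\mathbf G$, the representation $\pi_\xi$ has a non-zero invariant seminorm if and only if \eqref{cond} holds.
\end{enumerate}
\end{theorema}

Theorem A applies, for instance, to symplectic, orthogonal, unitary and exceptional groups over any unramified $F$. Part (1) does not require $\pi_\xi$ to be irreducible. It therefore also covers the reducible representations that occur in the Breuil--Schneider conjecture.

\begin{corthma}[Corollary \ref{corBS}]
Let $F/\Qp$ be unramified and $p\ge n$. Let $V$ be an $n$-dimensional crystalline representation of $\mathrm{Gal}(\overline F/F)$ whose Hodge--Tate weights at each embedding are distinct and differ by at most $p$. Then the representation $\mathrm{BS}(V)$ of $\mathrm{GL}_n(F)$ attached to $V$ in \cite{BS07} has an invariant norm.
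\end{corthma}

Compared with \cite{CEG}, this allows $V$ to be non-generic, allows $p=n$, and allows the weights to span an interval of length $p$. It does not give an admissible completion.

The freeness in Theorem A also controls deformations of the weight. For adjoint $\mathbf G$, let $\pi(\mu,a)$ be the locally algebraic unramified principal series of weight $\mu$ whose normalized Iwahori--Hecke eigenvalues are $a=(a_1,\dots,a_r)$; see \S\ref{s4}.

\begin{theoremb}[Theorem \ref{thmB}]
Let $\mathbf G$ be adjoint, $p\ge h$, and let $\mu_0$ be $p$-small. Suppose that $a$ has non-critical slope for $\mu_0$, and that $\pi(\mu_0,a)\cong\pi_\xi$ with $\xi$ satisfying \eqref{cond}. Then $\pi(\mu,a)$ has a non-zero invariant seminorm for all dominant $\mu$ which are $p$-adically close enough to $\mu_0$.
\end{theoremb}

We do not prove the conjecture in full. Ramified base fields are not treated. Outside the $p$-small range we reach only the parameters in Theorem B, and the neighbourhood of $\mu_0$ there is not explicit.

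Our method resembles in outline the one which Nadimpalli and Sheth \cite{NS} use for $\mathrm{GL}_2(D)$, following Vign\'eras \cite{Vig08} and Hu. They present a representation as $H_0$ of a coefficient system on the tree and put lattices on that system. For tame principal series they then check, by a computation on the unipotent radical, that enlarging the support does not enlarge the lattices. In rank $r$ we present $\pi_\xi$ by a Koszul complex. The analogous check is the exactness of finitely many finite-dimensional complexes $C(S)$ of representations of $\mathbf N(\Zp)$ in characteristic $p$. The lowest cohomology of $C(S)$ has a non-zero invariant vector, so it is detected by the cohomology of $\mathbf N(\Zp)$. Shapiro's lemma then reduces the problem to one consequence of Kostant's theorem: a class of degree $j$ involves at most $j$ simple roots.

Filtering $\UU$ by distance in the building, and reducing to a question about $\mathbf N(\Zp)$, are ideas of \cite{GK14}. Studying such modules through their unipotent cohomology goes back to \cite{Eme08}. Versions of Kostant's theorem for $p$-adic unipotent groups appear in \cite{Ron20,KP}.

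\medskip
\noindent{\it Organization}: In \S\ref{s2} we reduce the freeness of $\UU$ to the exactness of the complexes $C(S)$. In \S\ref{s3} we prove this exactness for $p$-small weights, and deduce Theorem A and its corollary. Theorem B is proved in \S\ref{s4}.

\medskip
\noindent{\bf Notation and convention}: Fix a Borel subgroup $\mathbf B=\mathbf T\mathbf N$ over $\Zp$, with opposite $\mathbf B^-=\mathbf T\mathbf N^-$. Let $\mathbf S\subseteq\mathbf T$ be the maximal split subtorus. Put $N_0=\mathbf N(\Zp)$, and let $I\subseteq K$ be the preimage of $\mathbf B(\Fp)$. Let $W$ be the relative Weyl group, with simple reflections $s_1,\dots,s_r$; its elements are lifted to $K$. The set $\Delta$ of absolute simple roots is the union of the corresponding Galois orbits $\Delta_1,\dots,\Delta_r$. The group $\mathbf G$ splits over the unramified extension of some degree $f$, and we assume that $E$ contains it. We write $k$ for the residue field of $E$ and put $\tau=\sigma^\circ\otimes_\OO k$. An integral structure is a $G$-stable free $\OO$-submodule which spans the representation.

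Let $X=X_*(\mathbf S)$. For $\lambda\in X$ put $t_\lambda=\lambda(p)$, $|\lambda|=\langle2\rho,\lambda\rangle$, and $\lambda_i=\langle\alpha,\lambda\rangle$ for $\alpha\in\Delta_i$. Let $X^+$ (resp.\ $X^0$) consist of the $\lambda$ with all $\lambda_i\geq0$ (resp.\ all $\lambda_i=0$). For $\lambda\in X^+$ put
\[
K_\lambda=K\cap t_\lambda Kt_\lambda^{-1},\qquad N_\lambda=t_\lambda N_0t_\lambda^{-1}=N_0\cap K_\lambda .
\]
Condition (Z) says that there are $\omega_1,\dots,\omega_r\in X$ with $(\omega_i)_j=\delta_{ij}$. In that case we put $\omega_J=\sum_{i\in J}\omega_i$ and $Y=\bigoplus_i\mathbb Z_{\ge0}\,\omega_i$, so that $X^+=X^0\oplus Y$.

We write $[g,v]$ for the element $g\otimes v$ of $\UU=\OO[G]\otimes_{\OO[K]}\sigma^\circ$. For $\lambda\in X^+$, the operator $P_\lambda=p^{\langle\mu,\lambda\rangle}\sigma(t_\lambda)^{-1}$ acts on the weight $\mu-\beta$ by $p^{\langle\beta,\lambda\rangle}$. So it preserves $\sigma^\circ$. On $\tau$ it is the projector onto the weights with $\langle\beta,\lambda\rangle=0$. The algebra $\HH$ is commutative, and the operators
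\[
T_\lambda[g,v]=\sum_{x\in K/K_\lambda}[gxt_\lambda,\,P_\lambda x^{-1}v],\qquad\lambda\in X^+,
\]
form an $\OO$-basis of it (cf.\ \cite{ST06}). Indeed, $\sigma$ extends to $G$ and is absolutely irreducible on every open subgroup. For $\lambda\in X^0$ we have $T_\lambda[g,v]=[gt_\lambda,v]$. We abbreviate $T_i=T_{\omega_i}$ and $P_i=P_{\omega_i}$.

\section{Complexes of lattices and an integrality criterion}\label{s2}

In this section $p$ and $\mu$ are arbitrary. By the Cartan decomposition, $\UU=\bigoplus_{\lambda\in X^+}\UU_\lambda$, where $\UU_\lambda$ is spanned by the $[gt_\lambda,v]$ with $g\in K$. We use two standard facts \cite[(4.4.4)]{BT72}, for $\lambda,\nu\in X^+$.
\begin{itemize}
\item If $t_\kappa\in Kt_\lambda Kt_\nu K$ with $\kappa\in X^+$, then $\lambda+\nu-\kappa$ is a sum of positive coroots. In particular, $\kappa=\lambda+\nu$ or $|\kappa|<|\lambda+\nu|$.
\item $Kt_\lambda K\cap t_{\lambda+\nu}Kt_\nu^{-1}K=t_\lambda K$. In particular, $K_{\lambda+\nu}\subseteq K_\lambda$.
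\end{itemize}
Let $T_\nu^\tp:\UU_\lambda\to\UU_{\lambda+\nu}$ be the corresponding component of $T_\nu$.

\begin{lemma}\label{top}
For $g\in K$ we have
\begin{equation}\label{topf}
T_\nu^\tp[gt_\lambda,v]=\sum_{y\in K_\lambda/K_{\lambda+\nu}}[gyt_{\lambda+\nu},\,P_\nu(t_\lambda^{-1}y^{-1}t_\lambda)v].
\end{equation}
The difference $T_\nu T_\lambda-T_{\lambda+\nu}$ is a combination of $T_\kappa$ with $|\kappa|<|\lambda+\nu|$. Hence $T^\tp_\nu T^\tp_\lambda=T^\tp_{\lambda+\nu}$, and under {\rm (Z)} the algebra $\HH$ is the polynomial ring $\OO[X^0][T_1,\dots,T_r]$.
\end{lemma}

\begin{proof}
Suppose $t_\lambda xt_\nu K=yt_{\lambda+\nu}K$ with $x,y\in K$. The second fact above gives $y\in K_\lambda$. Conversely, any $y\in K_\lambda$ arises from $x=t_\lambda^{-1}yt_\lambda$. This proves \eqref{topf}. Since $P_\nu(t_\lambda^{-1}y^{-1}t_\lambda)P_\lambda=P_{\lambda+\nu}y^{-1}$, the component of $T_\nu T_\lambda[1,v]$ in $\UU_{\lambda+\nu}$ is $T_{\lambda+\nu}[1,v]$. The other assertions follow by triangularity.
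\end{proof}

For the rest of this section assume (Z). The $T_i^\tp$ make
\[
\VV=\bigoplus_{\lambda\in Y}\UU_\lambda\otimes_\OO k
\]
a $Y$-graded module over $R=k[T_1,\dots,T_r]$. We cut it into cells. For $w\in W$ put $N^w=N_0\cap w^{-1}Iw$, and let $\omega(w)$ be the sum of the $\omega_i$ with $\ell(ws_i)<\ell(w)$. For $\lambda\in Y$ let $W_\lambda=\langle s_i:\lambda_i=0\rangle$. Then $w$ is the shortest element of $wW_\lambda$ exactly when $\lambda\in\omega(w)+Y$. For such a pair, let $\VV_{w,\lambda}$ be the span of the $[wnt_\lambda,v]$ with $n\in N^w$ and $v\in\tau$.

\begin{lemma}\label{cells}
\begin{enumerate}
\item[]
\item We have $N_\lambda\subseteq N^w$ if $\lambda\in\omega(w)+Y$, and $\UU_\lambda\otimes k$ is the direct sum of the $\VV_{w,\lambda}$.
\item For $n\in N^w$, modulo the cells $\VV_{w',\lambda+\omega_i}$ with $\ell(w')>\ell(w)$,
\begin{equation}\label{cellf}
T_i^\tp[wnt_\lambda,v]\equiv\sum_{m\in N_0/N_{\omega_i}}[wnt_\lambda mt_{\omega_i},\,P_im^{-1}v].
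\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\mathbf L_\lambda$ be the centralizer of $\lambda$. The group $K_\lambda$ contains $\mathbf B^-(\Zp)$. Its reduction modulo $p$ is the group of $\Fp$-points of the parabolic $\mathbf L_\lambda\mathbf N^-$. So the Bruhat decomposition gives $K=\bigsqcup_{w\in W/W_\lambda}IwK_\lambda$. The Iwahori decomposition of $w^{-1}Iw$ gives $IwK_\lambda=wN^wK_\lambda$. If $w$ is shortest in $wW_\lambda$, then $w(\mathbf N\cap\mathbf L_\lambda)w^{-1}\subseteq\mathbf N$. As $N_\lambda$ reduces into $(\mathbf N\cap\mathbf L_\lambda)(\Fp)$, we get $N_\lambda\subseteq N^w$. Thus $IwK_\lambda/K_\lambda\cong N^w/N_\lambda$, which gives the decomposition.

(2) Apply \eqref{topf} with $g=wn$. Each $wny$ lies in $IwK_\lambda$, and hence in $Iw'K_{\lambda+\omega_i}$ for some $w'\in wW_\lambda$. Either $w'=w$ or $w'$ is longer than $w$. We may take $w'=w$ exactly when $y\in N^wK_{\lambda+\omega_i}$. Since $N^w\cap K_\lambda=N_\lambda$, such $y$ are represented by the elements $t_\lambda mt_\lambda^{-1}$ with $m\in N_0/N_{\omega_i}$.
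\end{proof}

Thus the filtration of $\VV$ by the length of $w$ is $R$-stable. Its graded pieces are direct sums of the $R$-modules $\VV_w=\bigoplus_{\lambda\in\omega(w)+Y}\VV_{w,\lambda}$, on which $T_i$ acts by the right side of \eqref{cellf}.

Take $w=1$ and put $C_\lambda=\VV_{1,\lambda}$. This is the representation of $N_0$ induced from $\tau$, where $N_\lambda$ acts on $\tau$ through $n\mapsto t_\lambda^{-1}nt_\lambda$. Let $\partial_i:C_\lambda\to C_{\lambda+\omega_i}$ be the commuting $N_0$-equivariant maps given by \eqref{cellf}. For $S\subseteq\{1,\dots,r\}$ we get a complex
\[
C(S):\qquad \tau=C_0\longrightarrow\bigoplus_{i\in S}C_{\omega_i}\longrightarrow\bigoplus_{J\subseteq S,\ |J|=2}C_{\omega_J}\longrightarrow\cdots\longrightarrow C_{\omega_S}.
\]
It lies in degrees $0,\dots,|S|$, and its differential is $\sum\pm\partial_i$ with the Koszul signs.

\begin{theorem}\label{crit}
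Suppose that $H^m(C(S))=0$ for all $S$ and all $m<|S|$. Then $\UU$ is a free $\HH$-module.
\end{theorem}

\begin{proof}
Fix $w$ and $\lambda\in\omega(w)+Y$. Put $S=\{i:\lambda_i>\omega(w)_i\}$ and $\lambda'=\lambda-\omega_S$. The part of degree $\lambda$ of the Koszul complex of $T_1,\dots,T_r$ on $\VV_w$ has terms $\VV_{w,\lambda'+\omega_J}$ for $J\subseteq S$, in homological degree $|S|-|J|$. By \eqref{cellf} this complex is
\[
k[N^wt_{\lambda'}]\otimes_{k[N_0]}C(S).
\]
Here $N^wt_{\lambda'}$ is a free right $N_0$-set, because $N_{\lambda'}\subseteq N^w$. So the hypothesis gives $\mathrm{Tor}_1^R(k,\VV_w)=0$. By the graded Nakayama lemma, each $\VV_w$ is free over $R$. Hence so is $\VV$.

Lift a homogeneous $R$-basis of $\VV$ to elements $b\in\UU_{\lambda(b)}$. Each $\UU_\lambda$ is a finite free $\OO$-module. So for $\lambda\in Y$, the elements $T_\nu^\tp b$ with $\nu+\lambda(b)=\lambda$ form an $\OO$-basis of $\UU_\lambda$. Translating by $X^0$, the same holds for all $\lambda\in X^+$. By induction on $|\lambda|$, the elements $T_\nu b$ with $\nu\in X^+$ form an $\OO$-basis of $\UU$. Since the $T_\nu$ are a basis of $\HH$, the $b$ are an $\HH$-basis of $\UU$.
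\end{proof}

\section{Integrality for $p$-small weights}\label{s3}

We keep assuming (Z) until the proof of Theorem \ref{thmA}. Let $c_i:N_0\to N_0$ be conjugation by $t_{\omega_i}$. Since $P_i\,c_i(n)=n\,P_i$ on $\tau$, the pair $(c_i,P_i)$ defines an endomorphism $e_i$ of the finite-dimensional continuous cohomology group $H^j(N_0,\tau)$. On cochains,
\[
(e_iz)(n_1,\dots,n_j)=P_i\,z(c_in_1,\dots,c_in_j).
\]
The $e_i$ commute with each other.

\begin{proposition}\label{shap}
Suppose that for every $j<|S|$ the operators $e_i$ with $i\in S$ have no common kernel on $H^j(N_0,\tau)$. Then $H^m(C(S))=0$ for $m<|S|$.
\end{proposition}

\begin{proof}
Let $\mathrm{pr}_\lambda:C_\lambda\to\tau$ extract the vector $v$ in the component $[t_\lambda,v]$. By Shapiro's lemma, pull-back along conjugation by $t_\lambda$, followed by $\mathrm{pr}_\lambda$, is an isomorphism $H^j(N_0,C_\lambda)\cong H^j(N_0,\tau)$. Formula \eqref{cellf} gives $\mathrm{pr}_{\lambda+\omega_i}\circ\partial_i=P_i\circ\mathrm{pr}_\lambda$. So these isomorphisms turn $\partial_i$ into $e_i$.

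It follows that the $j$-th row of the spectral sequence
\[
E_1^{m,j}=H^j(N_0,C(S)^m)\Longrightarrow\mathbb H^{m+j}(N_0,C(S))
\]
is the Koszul complex of $(e_i)_{i\in S}$ on $H^j(N_0,\tau)$. Commuting operators with no common kernel on a finite-dimensional space generate the unit ideal of the algebra which they generate. Their Koszul complex is therefore acyclic. So the rows with $j<|S|$ are exact, and $\mathbb H^m(N_0,C(S))=0$ for $m<|S|$.

Now let $m$ be minimal with $H^m(C(S))\ne0$. Then $\mathbb H^m(N_0,C(S))=H^m(C(S))^{N_0}$. This is non-zero because $N_0$ is pro-$p$ and $k$ has characteristic $p$. Hence $m\ge|S|$.
\end{proof}

Let $\nn$ be the Lie algebra of $\mathbf N$ over $\Zp$. We use Kostant's theorem in characteristic $p$ in the following form (\cite{PT02}, \cite[Theorem 4.1.1]{UGA}). If $p\ge h$ and $\mu$ is $p$-small, then the weights of $\mathbf T_k$ on $H^j(\nn_k,\tau)$ are
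\begin{equation}\label{kostant}
u(\mu+\rho)-\rho,\qquad u\text{ in the absolute Weyl group},\quad\ell(u)=j .
\end{equation}

\begin{proposition}\label{kost}
If $p\ge h$ and $\mu$ is $p$-small, the hypothesis of Proposition \ref{shap} holds for every $S$.
\end{proposition}

\begin{proof}
Grade $\nn=\bigoplus_{a\ge1}\nn_a$ by the height of roots. The nilpotency class of $\nn$ is at most $h-1<p$. So $\exp:\nn\to N_0$ is a bijection, and the Campbell--Hausdorff series has $p$-integral coefficients in all degrees that occur. It follows that
\[
\mathrm{val}\Big(\exp\sum_aZ_a\Big)=\min_a\big(2a+v_p(Z_a)\big),\qquad Z_a\in\nn_a,
\]
is a $p$-valuation on $N_0$. Its graded Lie algebra is $\nn\otimes_{\Zp}\gr\Zp$.

Choose a basis $(Z_b)$ of $\nn$ made of weight vectors for $\mathbf S$, with weights $\alpha_b$, and put $g_b=\exp Z_b$. By Lazard's theorem (\cite[III.2.3.3]{Laz65}, \cite[\S28]{Sch11}), the ordered monomials in the $g_b-1$ form a topological basis of $\Lambda=k[[N_0]]$. The associated filtration has $\gr\Lambda=U(\nn_k)$, and the symbol of $g_b-1$ is $Z_b$.

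Place the weight $\mu-\beta$ of $\tau$ in degree $-2\,\mathrm{ht}(\beta)$. Then $g_b-1$ acts on $\tau$ as $Z_b$ plus terms which raise the degree further. So $\tau$ is a filtered $\Lambda$-module, and $\gr\tau$ is $\tau$ with its action of $\nn_k$.

The operator $P_i$ has degree $0$. We also have
\[
c_i(g_b-1)=(g_b-1)^{p^{\langle\alpha_b,\omega_i\rangle}} .
\]
So $c_i$ is a filtered endomorphism of $\Lambda$. The map $\gr c_i$ fixes $Z_b$ if $\langle\alpha_b,\omega_i\rangle=0$, and kills it otherwise.

Since $\Lambda$ is complete, the Chevalley--Eilenberg resolution of $k$ over $\gr\Lambda$ lifts to a resolution $F_\bullet$ by finite filtered free $\Lambda$-modules \cite[V.2.1]{Laz65}. The identity of $k$ lifts to a filtered $c_i$-semilinear endomorphism of $F_\bullet$. The finite-dimensional filtered complex $\mathrm{Hom}_\Lambda(F_\bullet,\tau)$ computes $H^*(N_0,\tau)$, and its graded complex computes $H^*(\nn_k,\tau)$. Thus $H^j(N_0,\tau)$ has a finite filtration which is stable under all the $e_i$. The associated graded space is a subquotient of $H^j(\nn_k,\tau)$, on which $e_i$ acts through the endomorphism $\bar e_i$ defined by $(\gr c_i,P_i)$.

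A Lie algebra cochain of weight $\mu-\beta$ is fixed by $\bar e_i$ if $\langle\beta,\omega_i\rangle=0$, and is killed by it otherwise. So the $\bar e_i$ are simultaneously diagonalizable. If the $e_i$ with $i\in S$ have a common kernel on $H^j(N_0,\tau)$, then $H^j(\nn_k,\tau)$ must have a weight $\mu-\beta$ with $\langle\beta,\omega_i\rangle\neq0$ for all $i\in S$. By \eqref{kostant}, $\beta=(\mu+\rho)-u(\mu+\rho)$ with $\ell(u)=j$. This is a combination of the simple roots in a reduced word for $u$, and there are at most $j$ of these. They must meet each $\Delta_i$ with $i\in S$. Hence $j\ge|S|$.
\end{proof}

\begin{theorem}\label{thmA}
Let $p\ge h$ and let $\mu$ be $p$-small. If $\mathbf G$ satisfies {\rm (Z)}, then $\UU$ is free over $\HH$, and $\UU\otimes_{\HH,\xi}\OO$ is an integral structure in $\pi_\xi$ for every $\xi:\HH\to\OO$. For any $\mathbf G$, the representation $\pi_\xi$ has a non-zero invariant seminorm if and only if $\xi(\HH)\subseteq\OO$.
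\end{theorem}

\begin{proof}
Under (Z), freeness follows from Theorem \ref{crit} and Propositions \ref{shap} and \ref{kost}. Then $\UU\otimes_{\HH,\xi}\OO$ is a non-zero free $\OO$-module with generic fibre $\pi_\xi$. The necessity of \eqref{cond} was shown in the introduction. It remains to prove sufficiency without (Z).

Let $\mathbf Z$ be the centre of $\mathbf G$, and put $\widetilde{\mathbf G}=(\mathbf G\times\mathbf T)/\mathbf Z$, with $\mathbf Z$ embedded antidiagonally. We mark the objects attached to $\widetilde{\mathbf G}$ with a tilde. The map $(t,t')\mapsto(tt',\bar t)$ identifies $\widetilde{\mathbf T}$ with $\mathbf T\times\mathbf T_{\rm ad}$, so $\widetilde{\mathbf G}$ satisfies (Z). Extend $\sigma$ by letting the central copy of $\mathbf T$ act through $\mu$. The extended weight is again $p$-small.

We have $G\cap\widetilde K=K$ and $\widetilde K=K\,\widetilde{\mathbf T}(\Zp)$. So $\UU\subseteq\widetilde\UU$. For $\lambda\in X^+$, the operator $\widetilde T_\lambda$ restricts to $T_\lambda$. The algebra $\widetilde\HH$ is graded by $\widetilde X/X$, and restriction identifies its part of degree $0$ with $\HH$.

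The subgroup $X+\widetilde X^0$ has finite index in $\widetilde X$. Hence the finitely generated algebra $\widetilde\HH$ is integral over the sum of its graded pieces with degree in $(X+\widetilde X^0)/X$. That sum is a Laurent polynomial ring over $\HH$, since $\widetilde X^0/X^0$ is free. So $\xi:\HH\to\OO$ extends to a character $\widetilde\xi:\widetilde\HH\to\OO'$, where $\OO'$ is the ring of integers of a finite extension of $E$.

By the first part, $\widetilde\pi_{\widetilde\xi}$ is non-zero and has an invariant norm. It is generated by the image of $\sigma$, so the $G$-map $\pi_\xi\to\widetilde\pi_{\widetilde\xi}$ is non-zero. Pulling back the norm gives the required seminorm.
\end{proof}

\begin{corollary}\label{corBS}
Let $F/\Qp$ be unramified and $p\ge n$. Let $V$ be an $n$-dimensional crystalline representation of $\mathrm{Gal}(\overline F/F)$ whose Hodge--Tate weights at each embedding are distinct and differ by at most $p$. Then $\mathrm{BS}(V)$ has an invariant norm.
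\end{corollary}

\begin{proof}
The group $\mathbf G=\mathrm{Res}_{\OO_F/\Zp}\mathrm{GL}_n$ satisfies (Z) and has $h=n$. The algebraic factor of $\mathrm{BS}(V)$ has a highest weight $\mu$ for which the numbers $\langle\mu+\rho,\alpha^\vee\rangle$ are differences of Hodge--Tate weights. So $\mu$ is $p$-small.

The smooth factor is the standard module whose Langlands quotient is the spherical representation attached to $V$. By \cite[Proposition 3.10]{CEG}, this standard module is a specialization of $\cInd_K^G\mathbf 1$, whether or not it is irreducible. Thus $\mathrm{BS}(V)\cong\pi_\xi$ for some $\xi$. The Hodge filtration of $D_{\rm cris}(V)$ is admissible, and this implies \eqref{cond} by \cite[\S3]{BS07}. Now apply Theorem \ref{thmA}.
\end{proof}

\section{Integrality for large weights}\label{s4}

In this section $\mathbf G$ is adjoint, and we write $\sigma_\mu$ for $\sigma$. On $\cInd_I^G\sigma_\mu$ there are commuting operators
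\begin{equation}\label{Ui}
U_i[g,v]=\sum_{m\in N_0/N_{\omega_i}}[gmt_{\omega_i},\,P_im^{-1}v].
\end{equation}
For $a\in(\OO\setminus\{0\})^r$, let $\KK(\sigma_\mu)$ be the Koszul complex of the $U_i-a_i$ on $\cInd_I^G\sigma_\mu$. Put $\pi(\mu,a)=H_0(\KK(\sigma_\mu))$.

Up to scalars, the $U_i$ and their inverses generate Bernstein's commutative subalgebra of the Iwahori--Hecke algebra. The latter is free over this subalgebra \cite{Lus89}. By Borel's equivalence \cite{Bor76}, the complex $\KK(\sigma_\mu)$ is therefore a resolution of $\pi(\mu,a)$, which is an unramified principal series tensored with $\sigma_\mu$. We say that $a$ has \emph{non-critical slope} for $\mu$ if
\[
v_p(a_i)<\langle\mu,\alpha^\vee\rangle+1\qquad\text{for all $i$ and all }\alpha\in\Delta_i .
\]

We place the $\sigma_\mu$ inside a single Banach space. Let $A$ be the Tate algebra over $E$ of the $p$-adic completion of $\mathbf N$, with its supremum norm. For $x\in I$ and a point $n$ of this completion, write $x^{-1}n=n'u^-s$ with $n'\in\mathbf N$, $u^-\in\mathbf N^-$ and $s\in\mathbf T$. Put
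\[
(x\varphi)(n)=\mu(s)^{-1}\varphi(n'),\qquad (P_i\varphi)(n)=\varphi(t_{\omega_i}nt_{\omega_i}^{-1})\qquad(\varphi\in A).
\]
This makes $A$ an isometric representation $A_\mu$ of $I$. Sending $v$ to the function whose value at $n$ is the highest weight coordinate of $n^{-1}v$ embeds $\sigma_\mu$ in $A_\mu$, compatibly with $I$ and the $P_i$.

Let $B$ be a closed subquotient of $A_\mu$ which is stable under $I$ and the $P_i$. Formula \eqref{Ui} defines operators of norm at most $1$ on the completion of $\cInd_I^GB$ for the supremum norm. Let $\widehat\KK(B)$ be the Koszul complex of the $U_i-a_i$ on this completion. The functor $\widehat\KK$ is exact.

\begin{lemma}\label{class}
If $a$ has non-critical slope for $\mu$, then $\widehat\KK(\sigma_\mu)\to\widehat\KK(A_\mu)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
For $\alpha\in\Delta$, let $R_\alpha$ be the derivation of $A$ given by right translation along the root subgroup of $\alpha$. Let $A^\alpha$ be the kernel of $R_\alpha^{\langle\mu,\alpha^\vee\rangle+1}$. Each $A^\alpha$ is closed and $I$-stable, and $\bigcap_\alpha A^\alpha=\sigma_\mu$. This is the beginning of the analytic BGG resolution \cite{Jon11}.

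The monomials in the root coordinates form an orthonormal basis of $A$. They have weights $\beta\in\mathbb Z_{\ge0}\Delta$, and $P_i$ acts on the weight $\beta$ by $p^{\langle\beta,\omega_i\rangle}$. The operator $R_\alpha$ lowers weights by $\alpha$. So $A^\alpha$ is the closure of the sum of its weight spaces. It contains every weight space of $A$ for which the coefficient of $\alpha$ in $\beta$ is at most $\langle\mu,\alpha^\vee\rangle$.

Order $\Delta$ and intersect the $A^\alpha$ one at a time. This gives a finite filtration of $A_\mu/\sigma_\mu$. Let $B$ be the graded piece belonging to $\alpha\in\Delta_i$. By the previous paragraph, $P_i$ has norm at most $|p|^{\langle\mu,\alpha^\vee\rangle+1}<|a_i|$ on $B$. The same bound holds for $U_i$. So $U_i-a_i$ is invertible and $\widehat\KK(B)$ is acyclic.
\end{proof}

\begin{lemma}\label{pert}
Let $C_2\xrightarrow{d_2}C_1\xrightarrow{d_1}C_0$ be an exact sequence of $E$-Banach spaces in which $d_1$ has closed image different from $C_0$. If $d_1',d_2'$ are close enough to $d_1,d_2$ and $d_1'd_2'=0$, then $d_1'$ also has closed image different from $C_0$.
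\end{lemma}

\begin{proof}
By the open mapping theorem there is a constant $c$ such that every $z\in C_1$ can be written as $z=z'+d_2y$, with $\|z'\|\le c\|d_1z\|$ and $\|y\|\le c\|z\|$. Suppose that $\|d_j-d_j'\|\le\varepsilon<1/c$ for $j=1,2$. Then $z_1=z-d_2'y$ satisfies
\[
d_1'z_1=d_1'z,\qquad \|z_1\|\le\max\big(c\|d_1'z\|,\ c\varepsilon\|z\|\big).
\]
Iterating, every $x$ in the image of $d_1'$ has a preimage $z$ with $\|z\|\le c\|x\|$. So this image is closed. Moreover $\|x-d_1z\|\le c\varepsilon\|x\|$. If $d_1'$ were surjective, then successive approximation would make $d_1$ surjective too.
\end{proof}

\begin{theorem}\label{thmB}
Let $p\ge h$, let $\mu_0$ be $p$-small, and let $a$ have non-critical slope for $\mu_0$. Suppose that $\pi(\mu_0,a)\cong\pi_\xi$, where $\xi$ satisfies \eqref{cond} for the weight $\mu_0$. Then there is an integer $m$ such that $\pi(\mu,a)$ has a non-zero invariant seminorm for every dominant $\mu\in\mu_0+(p^f-1)p^mX^*(\mathbf T)$.
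\end{theorem}

\begin{proof}
Let $\UU$ be the universal module of weight $\mu_0$, and let $\mathcal L$ be the Koszul complex of the $T_i-\xi(T_i)$ on $\UU$. By Lemma \ref{top} and Theorem \ref{thmA}, $\mathcal L$ is a resolution of the non-zero free $\OO$-module $\UU\otimes_{\HH,\xi}\OO$ by free $\OO$-modules. It therefore splits over $\OO$. So the Banach completion $\widehat{\mathcal L}$ of $\mathcal L[1/p]$ is exact in positive degrees, and its first differential has closed proper image.

The complexes $\mathcal L[1/p]$ and $\KK(\sigma_{\mu_0})$ both resolve $\pi_\xi$. Their terms are of the form $Q\otimes\sigma_{\mu_0}$, with $Q$ a finitely generated projective smooth representation. So they are $G$-equivariantly homotopy equivalent. The lattices in their terms are finitely generated over $\OO[G]$, so all $G$-maps between the terms are bounded. The homotopy equivalence thus extends to the completions, and $\widehat\KK(\sigma_{\mu_0})$ has the two properties just found for $\widehat{\mathcal L}$.

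By Lemma \ref{class}, $\widehat\KK(A_{\mu_0})$ is exact in positive degrees and has $H_0\neq0$. The image of its first differential is also closed. Indeed, the map
\[
\widehat\KK(A_{\mu_0})_1\oplus\widehat\KK(\sigma_{\mu_0})_0\longrightarrow\widehat\KK(A_{\mu_0})_0
\]
is surjective, hence open. The preimage of that image is $\widehat\KK(A_{\mu_0})_1\oplus d_1\widehat\KK(\sigma_{\mu_0})_1$, which is closed.

Now let $\mu\equiv\mu_0$ modulo $(p^f-1)p^m$. In the definition of $A_\mu$, the element $s$ is constant modulo $p$ as a function of $n$, with value in $\mathbf T(\Fp)$. Hence $\mu(s)/\mu_0(s)\equiv1\pmod{p^{m+1}}$. Choosing representatives for $G/I$ identifies the terms of $\widehat\KK(A_\mu)$ with those of $\widehat\KK(A_{\mu_0})$. The differentials then differ by operators of norm at most $|p|^{m+1}$. For large $m$, Lemma \ref{pert} shows that $\Pi=H_0(\widehat\KK(A_\mu))$ is a non-zero Banach space, on which $G$ acts isometrically.

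For large $m$, a dominant $\mu$ in this congruence class satisfies $\langle\mu,\alpha^\vee\rangle\ge\langle\mu_0,\alpha^\vee\rangle$ for all $\alpha\in\Delta$. So $a$ has non-critical slope for $\mu$. By Lemma \ref{class}, the completion of $\cInd_I^G\sigma_\mu$ surjects onto $\Pi$. Hence the $G$-map $\pi(\mu,a)\to\Pi$ has dense image, and the norm of $\Pi$ pulls back to a non-zero invariant seminorm.
\end{proof}

\end{document}
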